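\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemma}[theo]{Lemma}
\newcommand{\R}{\mathbb R}
\newcommand{\cN}{\mathcal N}
\newcommand{\cE}{\mathcal E}
\newcommand{\cS}{\mathcal S}
\newcommand{\cK}{\mathcal K}
\newcommand{\cR}{\mathcal R}
\newcommand{\cO}{\mathcal O}
\newcommand{\eps}{\varepsilon}
\newcommand{\norm}[1]{\|#1\|}
\newcommand{\jw}{\langle w\rangle}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\DeclareMathOperator{\Ran}{Ran}
\DeclareMathOperator{\dist}{dist}

\title{Tunnel effect for the hypoelliptic Laplacian:\\
small eigenvalues in all degrees and Hodge theory}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\noindent{\bf Abstract}: We study Bismut's hypoelliptic Laplacian on forms of arbitrary degree over a closed Riemannian manifold. For every smooth potential and every fixed friction, we prove that at low temperature the bottom of the spectrum is real and agrees with that of the Witten Laplacian up to bounded factors, that the Hodge theorem holds, and that the heat semigroup returns to equilibrium with uniform bounds. For Morse potentials we obtain the Eyring--Kramers law in all degrees. At arbitrary temperature, the Hodge theorem holds above an explicit friction threshold. In the last part we show that a threshold is needed: on every closed oriented hyperbolic surface, the Hodge theorem fails for infinitely many values of the friction.

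\tableofcontents

\section{Introduction and statement of the main results}

Our aim is to describe the small eigenvalues of the hypoelliptic Laplacian in every degree, when the temperature $h$ tends to zero and the friction $\gamma>0$ is kept fixed. Let $(Q,g)$ be a closed Riemannian manifold of dimension $n$ with curvature tensor $R$, and let $V\in C^\infty(Q;\R)$. On the tangent bundle $\pi:M=TQ\to Q$ put
$$
H=V(x)+\tfrac12|v|^2,\qquad dm=(2\pi h)^{-n/2}e^{-H/h}\,dx\,dv .
$$
Given a local orthonormal frame $(e_i)$ on $Q$, let $e^i$ be the pull-backs to $M$ of the dual frame, and let $\hat e^i$ be the components of the covariant differential of $v$. Define a bilinear form on $T^*M$ by
\begin{equation}\label{A}
A(e^i,e^j)=0,\qquad A(e^i,\hat e^j)=-A(\hat e^i,e^j)=\delta_{ij},\qquad A(\hat e^i,\hat e^j)=\gamma\delta_{ij}.
\end{equation}
Extending it to $p$-forms by determinants and integrating against $dm$, we get a pairing $(\cdot,\cdot)_A$. The hypoelliptic Laplacian is
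\begin{equation}\label{P}
P=d\delta+\delta d,\qquad\text{where}\quad h(d\alpha,\beta)_A=(\alpha,\delta\beta)_A .
\end{equation}
On functions it is the Kramers--Fokker--Planck operator
$$
P^{(0)}=-v\cdot\nabla_x+\nabla V\cdot\nabla_v+\gamma(v\cdot\nabla_v-h\Delta_v).
$$
Up to conjugation, $\gamma P/(2h)$ is the operator of Bismut \cite{Bi,BL}, with the sign $+$, parameter $b=\sqrt{2h}/\gamma$ and potential $V/(2h)$; see also \cite{TTK}. We work in $L^2(dm)$, declaring orthonormal the frame
\begin{equation}\label{frame}
f^i=e^i+\gamma^{-1}\hat e^i,\qquad \hat f^i=\gamma^{-1}\hat e^i .
\end{equation}
We shall compare $P$ with the Witten Laplacian $W=h(dd^*+d^*d)$, where $d^*$ is the adjoint in $L^2(Q,e^{-V/h}dx)$. Its eigenvalues in a given degree $p$ are denoted by $\sigma_1\le\sigma_2\le\dots$.

\medskip
For Morse potentials on $\R^n$ and fixed friction, H\'erau, Hitrik and Sj\"ostrand \cite{HHS1,HHS2,HHS3} counted the small eigenvalues, found their asymptotics in degree $0$, and proved the return to equilibrium. These scalar results are extended in \cite{BLM,De}. Much less is known on forms. Bismut and Lebeau \cite{BL} proved that the Hodge theorem holds for small $b$, and for all $b$ outside a discrete set. Shen \cite{Sh} studied the low lying spectrum at fixed friction, with a view to analytic torsion, when $V$ is Morse and the metric is Euclidean in Morse coordinates.

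The closest result is due to Nier, Sang and White \cite{NSW}. They asked whether the exponentially small eigenvalues of $P$ are governed by the persistence bar code of $V$, as are those of $W$ \cite{LNV1,LNV2}. They proved this when the friction tends to infinity fast enough: $\gamma\ge Ch^{-3/2}$ if $V$ is Morse, and $\gamma\ge e^{\epsilon/h}$ if $V$ has finitely many critical values. They point out that the natural range is $b\le c\sqrt h$, that is, a large fixed friction, and leave it open even for Morse functions. The following theorem covers every fixed friction and every smooth potential.

\begin{theo}\label{main}
Let $\gamma>0$ and $V\in C^\infty(Q;\R)$. There exist $c,C,h_0>0$ such that for $0<h\le h_0$ the following holds in each degree $p$.
\begin{enumerate}
\item[\rm(i)] The spectrum of $P^{(p)}$ in $\Re z\le c\gamma$ consists of real semisimple eigenvalues $0\le\lambda_1\le\dots\le\lambda_N$, repeated with multiplicity. The kernel of $P^{(p)}$ is annihilated by $d$ and $\delta$, and is isomorphic to $H^p(Q;\mathbb C)$.
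\item[\rm(ii)] The spectral projection associated with any subset of these eigenvalues has norm at most $C$. If $\Pi_\lambda$ is the one associated with $\lambda$, then
\begin{equation}\label{return}
\Big\|e^{-tP^{(p)}}-\sum_{\lambda\le c\gamma}e^{-t\lambda}\Pi_\lambda\Big\|\le Ce^{-c\gamma t/2},\qquad t\ge0 .
\end{equation}
\item[\rm(iii)] We have $\sigma_j/C\le\gamma\lambda_j\le C\sigma_j$ for $j\le N$, and $\sigma_{N+1}\ge\gamma^2/C$.
\end{enumerate}
\end{theo}

No spectral gap is assumed, and $N$ may tend to infinity as $h\to0$. Suppose that $V$ has finitely many critical values. By \cite{LNV2}, for small $\epsilon>0$ the eigenvalues of $W^{(p)}$ in $(0,e^{-\epsilon/h}]$ correspond one to one to the finite bars of $V$ with an endpoint of degree $p$, and $-h\log\sigma_j$ tends to the length of the bar. By (iii), the same is true for $P^{(p)}$, whatever the friction.

For Morse potentials we can find the prefactors. If $k<0$, put
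\begin{equation}\label{mu}
\mu(k)=\tfrac12\big(\sqrt{\gamma^2+4|k|}-\gamma\big),\qquad s(k)=1+\frac{\mu(k)}\gamma=\frac{|k|}{\gamma\mu(k)},
\end{equation}
and put $s(k)=1$ if $k>0$. At each critical point take a $g$-orthonormal basis of eigenvectors of $V''$. Let $g_\gamma$ be any metric for which these bases are orthogonal, an eigenvector with eigenvalue $k$ having length $s(k)$.

\begin{theo}\label{morse}
Let $\gamma>0$ and let $V$ be a Morse function with $m_p$ critical points of index $p$. For $c$ small enough in Theorem {\rm\ref{main}} and $h\to0$, we have $N=m_p$ and
\begin{equation}\label{ratio}
\gamma\lambda_j=(1+o(1))\,\sigma_j(g_\gamma),\qquad j\le m_p,
\end{equation}
where $\sigma_j(g_\gamma)$ are the eigenvalues of the Witten Laplacian of $(Q,g_\gamma,V)$.
\end{theo}

Suppose for instance that $Q$ is oriented, and that the critical values and their differences are distinct. By \cite{LNV1}, a bar joining a critical point $x$ of index $p$ to a critical point $y$ of index $p+1$ gives $W$, in degrees $p$ and $p+1$, the eigenvalue
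$$
\frac{\varkappa^2}{2\pi}\,\frac{\prod_y|k|}{\prod_x|k|}\,\Big|\frac{\det V''(x)}{\det V''(y)}\Big|^{1/2}e^{-(V(y)-V(x))/h}(1+\cO(h)).
$$
The products run over the negative eigenvalues of the Hessians, and $\varkappa\ne0$ is a topological incidence coefficient. Passing to $g_\gamma$ replaces $k$ by $k/s(k)^2$. Thus (\ref{ratio}) gives the Eyring--Kramers law
\begin{equation}\label{EK}
\lambda=\frac{\varkappa^2}{2\pi}\,\frac{\prod_y\mu(k)}{\prod_x\mu(k)}\,\Big|\frac{\det V''(x)}{\det V''(y)}\Big|^{1/2}e^{-(V(y)-V(x))/h}(1+o(1)).
\end{equation}
For $p=0$ this is the formula of Kramers.

The next two results concern arbitrary temperatures. Put
$$
K=\norm{V''}_\infty+h\norm{R}_\infty .
$$

\begin{theo}\label{high}
There exist $c,C>0$, depending only on $n$, such that if $h>0$ and $\gamma^2\ge CK$, then the conclusions of Theorem {\rm\ref{main}} hold, and moreover
\begin{equation}\label{sharp}
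|\gamma\lambda_j-\sigma_j|\le C\,\frac{\sigma_j+K}{\gamma^2}\,\sigma_j,\qquad j\le N .
\end{equation}
\end{theo}

\begin{theo}\label{counter}
Let $Q$ be a closed oriented surface of curvature $-1$, let $V=0$, and put $t=h/\gamma^2=b^2/2$. If $J_{-t-1/2}(t)=0$, where $J_\nu$ is the Bessel function, then $\ker P^{(1)}$ contains a form which is not closed. This happens for some $t\in(0,\frac12)$ and for some $t$ in each interval $(m-\frac12,m+\frac12)$, $m=1,2,\dots$. For every $t\ge\frac12$, the operator $P^{(1)}$ has a negative eigenvalue.
\end{theo}

Thus the exceptional set of \cite{BL} can be infinite. We know of no earlier example in which it is nonempty.

\medskip
We follow the strategy of \cite{HHS2}, where supersymmetry controls the low lying spectral subspace and a comparison with quadratic models controls its complement. There the models sit at finitely many nondegenerate critical points and produce a spectral gap. Here we use the quadratic model at every point of $Q$, and derive from it a positivity estimate for an indefinite Hermitian form, which takes the place of the gap. This form is Bismut's, and its positivity on low lying eigenspaces is used in \cite{BL,HHS3,NSW}. Our estimate is a quantitative version of the notion of spectrum of positive type \cite{LMM}. The comparison of small eigenvalues through chain maps is in the spirit of \cite{GS}.

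The paper is organized as follows. Section 2 contains the algebraic identities. In section 3 we derive the return to equilibrium from the positivity estimate, and verify that estimate at high friction. Section 4 proves it at low temperature. The comparison with $W$ in section 5 completes the proofs of Theorems \ref{main} and \ref{high}. Morse potentials are treated in section 6, and hyperbolic surfaces in section 7.

\section{The supersymmetric structure}

In this section we express $P$ in the frame (\ref{frame}) and construct chain maps between forms on $M$ and on $Q$. Repeated indices are summed, and we compute at the center of a synchronous frame.

Put $w=v/\sqrt h$, $\partial_i=\partial_{w_i}$ and $a_i=\sqrt h\,\nabla_i$, where $\nabla_i$ is the horizontal covariant derivative. The adjoints are $\partial_i^*=w_i-\partial_i$ and $a_i^*=-a_i+h^{-1/2}\nabla_iV$. Let $\varphi_i^*=f^i\wedge$ and $\psi_i^*=\hat f^i\wedge$, and set
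$$
\eps_i=\varphi_i^*-\psi_i^*=e^i\wedge,\qquad \iota_i=\varphi_i+\psi_i .
$$
All the $\eps_i$ and $\iota_j$ anticommute with one another. The contraction $\iota_i$ kills the $e^j$ and sends $\hat e^j$ to $\gamma\delta_{ij}$. Write $R_{ijlk}=\langle R(e_i,e_j)e_l,e_k\rangle$ and $\Omega_{lk}=\frac12R_{ijlk}\eps_i\eps_j$. The structure equations give
\begin{equation}\label{D}
D:=\sqrt h\,d=\gamma\,\psi^*\!\cdot\partial+\eps\cdot a+\frac h\gamma\cR,\qquad \cR=\Omega_{lk}w_l\iota_k .
\end{equation}
We also write $D$ for $\sqrt h\,d$ on $Q$, so that $W=DD^*+D^*D$.

Let $U$ change $w$ into $-w$ in the coefficients of a form, and $\hat f^i$ into $-\hat f^i$, while fixing $f^i$. It is a unitary involution. Put
$$
[u,u']=(Uu|u').
$$
If $r(x,v)=(x,-v)$, then (\ref{A}) shows that the form $\gamma A(r^*\cdot,\cdot)$ is diagonal in the frame (\ref{frame}), with entries $1$ on $f^i$ and $-1$ on $\hat f^i$. Hence $[u,u']=\gamma^p(r^*u,\overline{u'})_A$ in degree $p$. Since $r^*$ commutes with $d$, we get $\delta=\sqrt h\,D^\sharp/\gamma$, where
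\begin{equation}\label{Dsharp}
D^\sharp=UD^*U=\gamma\,\partial^*\!\cdot\psi+a^*\!\cdot\iota+\frac h\gamma\cR^\sharp,\qquad
\cR^\sharp=-\tfrac12R_{ijlk}w_l\eps_k\iota_j\iota_i .
\end{equation}
It will be convenient to work with
$$
B=P/\gamma=\gamma^{-2}(DD^\sharp+D^\sharp D),\qquad \kappa=K/\gamma^2 .
$$
The operator $B$ commutes with $D$ and $D^\sharp$, and is symmetric for $[\cdot,\cdot]$. Bismut's Weitzenb\"ock formula takes the following form.

\begin{lemma}\label{weitz}
Put $\cN=\partial^*\!\cdot\partial+\psi^*\!\cdot\psi$ and $X=\partial^*\!\cdot a-a^*\!\cdot\partial$. Then
\begin{equation}\label{B}
B=\cN-\gamma^{-1}X+\gamma^{-2}\cK,\qquad
\cK=\big(V''_{ik}+hR_{ijlk}w_jw_l\big)\eps_i\iota_k+h\cK_0 .
\end{equation}
Here $\cK_0$ is an endomorphism independent of $w$, of norm at most $C_n\norm R_\infty$, which vanishes in degrees $0$ and $1$.
\end{lemma}

\begin{proof}
We expand the anticommutator of (\ref{D}) and (\ref{Dsharp}). First,
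$$
\{\psi^*\!\cdot\partial,\partial^*\!\cdot\psi\}=\cN,\qquad
\{\psi^*\!\cdot\partial,a^*\!\cdot\iota\}+\{\eps\cdot a,\partial^*\!\cdot\psi\}=-X,\qquad \{\cR,\cR^\sharp\}=0 .
$$
By the second Bianchi identity, $\{\eps\cdot a,\cR^\sharp\}$ equals $\frac14\sqrt h\,w_l\nabla_lR_{ijmk}\eps_i\eps_j\iota_m\iota_k$, and $\{\cR,a^*\!\cdot\iota\}$ is its opposite. Next,
$$
\{\eps\cdot a,a^*\!\cdot\iota\}=\eps_i\iota_k\big(V''_{ik}+hR_{iklj}w_l\partial_j-hR^\Lambda_{ik}\big),
$$
where $R^\Lambda$ is the curvature of the exterior algebra. Finally, modulo terms which are independent of $w$ and vanish on $1$-forms,
$$
\{\psi^*\!\cdot\partial,\cR^\sharp\}\equiv R_{kjli}w_l\partial_j\,\eps_i\iota_k,\qquad
\{\cR,\partial^*\!\cdot\psi\}\equiv R_{ijlk}\partial_j^*w_l\,\eps_i\iota_k .
$$
By the first Bianchi identity, the three terms containing $\partial_j$ or $\partial_j^*$ add up to $hR_{ijlk}(w_jw_l-\delta_{jl})\eps_i\iota_k$. On $1$-forms, the contribution of $\delta_{jl}$ cancels that of $R^\Lambda$.
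\end{proof}

The operator $X$ is the covariant derivative along the Hamilton field of $H$, and is antisymmetric. If $h\norm R_\infty/\gamma^2$ is smaller than a constant depending on $n$, as it will be until section 7, then (\ref{B}) gives
\begin{equation}\label{energy}
\Re(Bu|u)\ge\tfrac12(\cN u|u)-C_n\kappa\norm u^2 .
\end{equation}
Let $\cS$ be the space of forms $u$ such that $e^{-H/2h}u$ is a Schwartz form. We use two facts from \cite{Le} and \cite[Chapter 15]{BL}: $P$ satisfies local subelliptic estimates, and if $e^{-H/2h}u$ is tempered and $(P-z)u\in\cS$, then $u\in\cS$. They also hold for $P^*=UPU$. Together with (\ref{energy}), they show that the closure of $B+C_n\kappa$ from $\cS$ is m-accretive with compact resolvent, and that the generalized eigenforms lie in $\cS$.

\medskip
Let $\pi_0$ be the orthogonal projection onto $\ker\cN$. We identify $\ker\cN$ with the space of forms on $Q$ by $f^i\mapsto e^i$. Notice that $U=1$ on $\ker\cN$. The pull-back $\pi^*$ is a chain map of norm at most $2^{n/2}$, with $\pi_0\pi^*=1$ and $\iota_k\pi^*=0$. A chain map in the other direction is integration against the Mathai--Quillen form \cite{MQ}, which we now write down.

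\begin{lemma}\label{chain}
Put $\Theta=\frac h{2\gamma^2}\Omega_{lk}\iota_l\iota_k$ and $T=\pi_0e^\Theta$. Then $TD=DT$, $T\pi^*=1$, and $\norm{T-\pi_0}\le C_nh\norm R_\infty/\gamma^2$. There is an operator $G:\cS\to\cS$, of norm at most $C_n/\gamma$ in $L^2$, such that
\begin{equation}\label{homotopy}
1-\pi^*T=DG+GD .
\end{equation}
\end{lemma}

\begin{proof}
The operator $\Theta$ commutes with $\cR$, and with $\eps\cdot a$ by the second Bianchi identity. Its commutator with $\gamma\psi^*\!\cdot\partial$ is $-\frac h\gamma\Omega_{lk}\partial_l\iota_k$, which commutes with $\Theta$. Therefore
$$
D':=e^\Theta De^{-\Theta}=\gamma\,\psi^*\!\cdot\partial+\eps\cdot a+\frac h\gamma\Omega_{lk}\partial_l^*\iota_k .
$$
Since $\pi_0\psi_i^*=0$ and $\pi_0\partial_l^*=0$, we have $\pi_0D'=D\pi_0$. The assertions about $T$ follow, because $\Theta\pi^*=0$.

Next, $\{D',\partial^*\!\cdot\iota\}=\gamma\cN'$, where $\cN'=\partial^*\!\cdot\partial+\psi^*\!\cdot\iota$. The last term counts the factors $\hat e^i$. So $\cN'$ is conjugate to $\cN$ by the change of frame $f^i\mapsto e^i$, $\hat f^i\mapsto\hat f^i$, and its spectral projection at $0$ is $\pi^*\pi_0$. As $\cN'$ commutes with $D'$, we may take
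$$
G=\gamma^{-1}e^{-\Theta}(\partial^*\!\cdot\iota)\,\cN'^{-1}(1-\pi^*\pi_0)\,e^\Theta .\qedhere
$$
\end{proof}

\section{Positivity and return to equilibrium}

We shall now see that the spectral conclusions follow from one a priori estimate. Assume that there are $c_0,C_0>0$ such that, for $u\in\cS$ and $\Re z\le c_0$,
\begin{equation}\label{pos}
\Re(Bu|u)\ge-C_0\norm u^2,\qquad [u,u]\ge c_0\norm u^2-C_0\norm{(B-z)u}^2 .
\end{equation}
These inequalities extend to the domain of $B$.

\begin{prop}\label{abstract}
Assume {\rm(\ref{pos})}, and let $0<\tau\le\min(c_0,\sqrt{c_0/(2C_0)})$. The spectrum of $B$ in $\Re z\le\tau$ consists of finitely many nonnegative semisimple eigenvalues. On the sum $\cE$ of their eigenspaces, $|u|^2:=[u,u]$ satisfies
\begin{equation}\label{equiv}
|u|^2\le\norm u^2\le\frac2{c_0}|u|^2 .
\end{equation}
The spectral projection $\Pi$ onto $\cE$, and that associated with any subset of these eigenvalues, has norm at most $2/c_0$. With $C=C(c_0,C_0,\tau)$, we have
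\begin{equation}\label{complement}
\norm{(B-z)^{-1}(1-\Pi)}\le C\quad(\Re z\le\tau/2),\qquad
\norm{e^{-tB}(1-\Pi)}\le Ce^{-\tau t/2}\quad(t\ge0).
\end{equation}
\end{prop}

\begin{proof}
If $Bu=zu$ with $u\ne0$ and $\Re z\le c_0$, then $[u,u]>0$. Since $[Bu,u]$ is real, so is $z$. There is no Jordan block, for $u=(B-z)u'$ would give $[u,u]=0$. The spectrum being discrete and $\ge-C_0$ in this region, $\cE$ is finite dimensional. Different eigenspaces are orthogonal for $[\cdot,\cdot]$, so this form is positive definite on $\cE$. The operators $D$ and $D^\sharp$ preserve $\cE$ and are adjoint to each other there. Hence $\gamma^2B$ is the Hodge Laplacian of the finite dimensional complex $(\cE,D,|\cdot|)$, and its eigenvalues are nonnegative.

Let $\Lambda$ be the maximum of $\norm u^2/|u|^2$ on $\cE\setminus0$. For $u\in\cE$ we have $\norm{Bu}^2\le\Lambda|Bu|^2\le\Lambda\tau^2|u|^2$. Then (\ref{pos}) with $z=0$ gives $c_0\Lambda\le1+C_0\tau^2\Lambda$, and (\ref{equiv}) follows. Any of the projections $\Pi'$ in the statement is orthogonal for $[\cdot,\cdot]$, so
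$$
\norm{\Pi'u}^2\le\Lambda[\Pi'u,u]\le\Lambda\norm{\Pi'u}\norm u .
$$

Let $\Re z\le\tau$ and $\norm u=1$. By (\ref{pos}), either $\norm{(B-z)u}^2\ge c_0/(2C_0)$, or $[u,u]\ge c_0/2$. In the second case, the imaginary part of $[(B-z)u,u]$ shows that $\norm{(B-z)u}\ge c_0|\Im z|/2$. Thus $Z(z)=(B-z)^{-1}(1-\Pi)$ is holomorphic for $\Re z\le\tau$, with
$$
\norm{Z(z)}\le C/\min(1,|\Im z|).
$$
For real $x\le\tau/2$, consider $((z-x)^2-\tau^2/4)Z(z)$ on the disc $|z-x|\le\tau/2$. On the boundary the scalar factor has modulus $\tau|\Im z|$. By the maximum principle, $Z$ is uniformly bounded for $|z-x|\le\tau/4$. This proves the first bound in (\ref{complement}).

The second follows from the Gearhart--Pr\"uss theorem on $\ker\Pi$. In its quantitative form \cite{HS2}, the constant depends only on the resolvent bound, on $\tau$, and on the a priori bound $\norm{e^{-tB}}\le e^{C_0t}$.
\end{proof}

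Since $e^{-tB}$ is a contraction on $(\cE,|\cdot|)$, we also get $\norm{e^{-tB}}\le C$ for all $t\ge0$.

\begin{lemma}\label{highpos}
If $\kappa$ is smaller than a constant depending on $n$, then {\rm(\ref{pos})} holds with $c_0=1/16$ and $C_0=16$.
\end{lemma}

\begin{proof}
We have $[u,u]\ge\norm u^2-2\norm{(1-\pi_0)u}^2\ge\norm u^2-2(\cN u|u)$. For $\Re z\le1/16$ and small $\kappa$, (\ref{energy}) then gives
$$
[u,u]\ge\tfrac12\norm u^2-4\norm{(B-z)u}\norm u\ge\tfrac14\norm u^2-16\norm{(B-z)u}^2 .\qedhere
$$
\end{proof}

\section{A positivity estimate at low temperature}

Our task here is to prove (\ref{pos}) for an arbitrary fixed $\gamma$ and small $h$. We begin with quadratic potentials on $\R^n$, where it is essential to have estimates that remain uniform when the Hessian degenerates. Put
$$
\norm u_\pm=\norm{(1+\cN)^{\pm1/2}u}.
$$
Multiplying forms by the square root of the density of $dm$ leaves $X$ unchanged and turns $\partial^*\!\cdot\partial$ into $-\Delta_w+|w|^2/4-n/2$. We call this the flat representation.

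For a real polynomial $q$ of degree at most $2$ on $\R^n_y$, let $P_q$ be the operator (\ref{P}) with $Q=\R^n$, $V=q$ and $h=1$. In the flat representation,
\begin{equation}\label{Pq}
P_q=\gamma\Big(-\Delta_w+\frac{|w|^2}4-\frac n2+\psi^*\!\cdot\psi\Big)-w\cdot\partial_y+\nabla q\cdot\partial_w+\frac1\gamma q''_{ik}\eps_i\iota_k .
\end{equation}
When $n=1$ and $q=ky^2/2$ with $k\ne0$, we write $P_k$. It is the sum of the scalar operator $P_k^{(0)}$ and of a constant matrix. This matrix is $0$ in degree $0$ and $\gamma$ in degree $2$. In degree $1$ its eigenvalues are the roots $m_\pm$ of $m^2-\gamma m+k=0$. If $k<0$, then $m_-=-\mu$ and $m_+=\gamma+\mu$, with $\mu=\mu(k)$ as in (\ref{mu}).

We recall the following facts about the quadratic operator $P_k^{(0)}$, see \cite{HHS1,HP}. It has compact resolvent and Schwartz generalized eigenfunctions. Its eigenvalues, with multiplicities, are
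$$
jm_++j'm_-\quad(k>0),\qquad jm_++(j'+1)\mu\quad(k<0),\qquad j,j'=0,1,\dots
$$
For $t>0$, Mehler's formula gives its semigroup a decaying Gaussian kernel in the flat representation, and this kernel depends continuously on $k\ne0$.

It follows that $0$ is a simple eigenvalue of $P_k$, and that the other eigenvalues have positive real parts. The kernel is spanned by $u_k=1$ if $k>0$, and by
\begin{equation}\label{uk}
u_k=e^{-\ell^2/2}d\ell,\qquad \ell=(\mu/\gamma)^{1/2}\big(w+(\mu+\gamma)y\big),\qquad\text{if }k<0 .
\end{equation}
Indeed, $P_k^{(0)}e^{-\ell^2/2}=\mu e^{-\ell^2/2}$, while $d\ell=(\mu/\gamma)^{1/2}((\mu+\gamma)f-\mu\hat f)$ is an eigenvector of the matrix with eigenvalue $-\mu$. For $k<0$ we compute
\begin{equation}\label{ukuk}
[u_k,u_k]=\mu(2\mu+\gamma)\iint e^{-\frac{2\mu+\gamma}{2\gamma}(w^2+|k|y^2)}\frac{dy\,dw}{\sqrt{2\pi}}=\sqrt{2\pi}\,\frac{\gamma\mu}{|k|^{1/2}}>0 .
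\end{equation}

\begin{lemma}\label{model}
Given $\gamma$ and $K_0$, there are $c,C>0$ such that
\begin{equation}\label{modelpos}
[u,u]\ge c\norm u^2-C\norm{(P_q-z)u}_-^2
\end{equation}
whenever $\norm{q''}\le K_0$, $\Re z\le c$, and $u$ is smooth, compactly supported in $y$, and Schwartz in $w$ in the flat representation.
\end{lemma}

\begin{proof}
We first claim that for $0<|k|\le K_0$ there is a bounded projection $\Pi_k$ commuting with $P_k$ such that, uniformly in $k$,
\begin{equation}\label{oned}
[u,u]\ge c\norm u^2\ \text{ on }\Ran\Pi_k,\qquad \norm{e^{-tP_k}}\le C,\qquad \norm{e^{-tP_k}(1-\Pi_k)}\le Ce^{-ct}.
\end{equation}
For $|k|\le c_1\gamma^2$ with $c_1$ small, this is given by Lemma \ref{highpos} and Proposition \ref{abstract}, whose proofs apply to $P_k$. For $c_1\gamma^2\le|k|\le K_0$, let $\Pi_k$ be the spectral projection onto $\mathbb Cu_k$. The compact operators $e^{-P_k}$ depend continuously on $k$ in norm. They have the simple eigenvalue $1$, and the rest of their spectrum lies in the open unit disc. The claim then follows from (\ref{ukuk}) and the compactness of this range of $k$.

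For fixed $u$ in the flat representation, both sides of (\ref{modelpos}) are continuous in $q$. We may thus assume that $q''$ is invertible and, after a translation and a rotation, that $q=\sum k_iy_i^2/2$. The Hilbert space is then a tensor product, with $U=\bigotimes U_i$ and $e^{-tP_q}=\bigotimes e^{-tP_{k_i}}$. Put $\Pi_q=\bigotimes\Pi_{k_i}$.

The compression of $U$ to $\Ran\Pi_q$ is a tensor product of operators $\ge c$, so it is $\ge c^n$. Also, $1-\Pi_q$ is a sum of $n$ products, each containing a factor $1-\Pi_{k_i}$. Hence $\norm{e^{-tP_q}(1-\Pi_q)}\le Ce^{-ct}$. Integrating in $t$, we get
\begin{equation}\label{dist}
\norm{(1-\Pi_q)u'}\le C\norm{(P_q-z)u'},\qquad\Re z\le c/2,
\end{equation}
for $u'$ in the domain of $P_q$.

Now let $F=(P_q-z)u$, and put $u''=(P_q-z+s_0)^{-1}F$ with $s_0$ large and fixed. By (\ref{energy}), $\norm{u''}\le C\norm F_-$. Moreover $(P_q-z)(u-u'')=s_0u''$. By (\ref{dist}), the distance from $u$ to $\Ran\Pi_q$ is at most $C\norm F_-$, and (\ref{modelpos}) follows.
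\end{proof}

\medskip
We return to $Q$. Let $u\in\cS$ and $\Re z\le c\le1$, and put
$$
F=(P-z)u,\qquad \mathsf m=\norm u+\norm F .
$$
By (\ref{energy}) we have $\norm u_+\le C\mathsf m$, and in particular $\norm{\jw u}\le C\mathsf m$. Since $X\jw=\cO(h^{-1/2})$, the commutator satisfies $\norm{[P,\jw]u}\le Ch^{-1/2}\mathsf m$. Applying (\ref{energy}) to $\jw u$, we find
$$
\norm{\jw u}_+^2\le Ch^{-1/2}\mathsf m^2+C\norm F\norm{\jw u}_+ ,
$$
so that
\begin{equation}\label{weighted}
\norm{\jw u}_+\le Ch^{-1/4}\mathsf m .
\end{equation}

Let $L\ge1$. Choose a partition $\sum\chi_j^2=1$ on $Q$, with $\chi_j$ supported in a ball $B(x_j,L\sqrt h)$ and $\sum|\nabla\chi_j|^2\le C/(L^2h)$. Put $u_j=\chi_ju$. Then $[u,u]=\sum[u_j,u_j]$, and $(P-z)u_j=\chi_jF-\sqrt h\,(w\cdot\nabla\chi_j)u$. Therefore
\begin{equation}\label{IMS}
\sum_j\norm{(P-z)u_j}^2\le2\norm F^2+CL^{-2}\mathsf m^2 .
\end{equation}

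On the $j$th ball we use normal coordinates $x=\sqrt h\,y$, and we trivialize the exterior algebra by radial parallel transport. We now let $w^i$ be the components of $v/\sqrt h$ in the \emph{coordinate} frame. With this choice the horizontal derivative in $X$ has exactly the Euclidean form:
\begin{equation}\label{local}
X=w\cdot\partial_y-\sqrt h\,\Gamma^i_{kl}w^kw^l\partial_{w^i}-h^{-1/2}(\nabla V)^i\partial_{w^i}+\sqrt h\,w^i\Gamma^\Lambda_i .
\end{equation}
Here the Christoffel symbols $\Gamma$ and the connection matrices $\Gamma^\Lambda$ are $\cO(L\sqrt h)$. In the flat representation the oscillator is $-g^{ik}\partial_{w^i}\partial_{w^k}+\frac14g_{ik}w^iw^k-\frac n2$, with $g_{ik}=\delta_{ik}+\cO(L^2h)$. Put
$$
q_j(y)=h^{-1/2}\nabla V(x_j)\cdot y+\tfrac12V''(x_j)y\cdot y .
$$
Then $h^{-1/2}\nabla V=\nabla q_j+\cO(L^2\sqrt h)$ and $V''=q_j''+\cO(L\sqrt h)$ on the ball. The curvature terms in (\ref{B}) are $\cO(h\jw^2)$. Comparing with (\ref{Pq}), we obtain
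\begin{equation}\label{error}
\norm{(P-P_{q_j})u_j}_-\le C_L\big(\sqrt h\,\norm{u_j}_++h\norm{\jw u_j}_+\big),
\end{equation}
where the last term accounts for the second term of (\ref{local}).

The Riemannian and Euclidean versions of the norms are equivalent, and those of $[u_j,u_j]$ differ by $\cO(L^2h)\norm{u_j}^2$. We apply Lemma \ref{model} to each $u_j$, with $K_0=\norm{V''}_\infty$, and sum over $j$. By (\ref{weighted}), (\ref{IMS}) and (\ref{error}),
$$
[u,u]\ge c\norm u^2-C\norm F^2-(CL^{-2}+C_Lh)\,\mathsf m^2 .
$$
Choosing first $L$ large and then $h$ small, we arrive at the following result.

\begin{prop}\label{lowpos}
For every $\gamma>0$ and $V\in C^\infty(Q;\R)$, there are $c_0,C_0,h_0>0$ such that {\rm(\ref{pos})} holds for $0<h\le h_0$.
\end{prop}

\section{Comparison with the Witten Laplacian}

In the setting of either Theorem \ref{main} or Theorem \ref{high}, Proposition \ref{abstract} now gives (ii) and the first sentence of (i), with $c=\tau$. It remains to compare the complex $(\cE,D,|\cdot|)$ with the de Rham complex of $Q$.

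Let $\nu_B^p(\theta)$ be the number of eigenvalues $\le\theta$ of $B$ on the coclosed $p$-forms of $\cE$. Let $\nu_W^p(\theta)$ be the corresponding number for $W/\gamma^2$. In either complex, the min-max principle shows that $\nu^p(\theta)$ is the largest dimension of a space of $p$-forms $\alpha$ which meets $\Ran D$ only at $0$, and on which
\begin{equation}\label{minmax}
\norm{D\alpha}^2\le\gamma^2\theta\,\dist(\alpha,\Ran D)^2 .
\end{equation}
In $\cE$, norms and distances refer to $|\cdot|$. We shall prove that, if $\tau$ and then $\theta_0>0$ are chosen small enough,
\begin{equation}\label{count}
\nu_W^p(\Lambda\theta)\ge\nu_B^p(\theta)\quad(0\le\theta\le\tau),\qquad
\nu_B^p(\Lambda\theta)\ge\nu_W^p(\theta)\quad(0\le\theta\le\theta_0).
\end{equation}
Here $\Lambda=C$ for Theorem \ref{main}, and $\Lambda=1+C(\theta+\kappa)$ for Theorem \ref{high}.

\subsection{Fixed friction}

Let $u\in\cE$ be coclosed and in the spectral subspace of $B$ for $[0,\theta]$, so that $|Du|\le\gamma\sqrt\theta\,|u|$. Since $D^\sharp u=0$, the form $u$ is orthogonal to all exact forms for $[\cdot,\cdot]$. By (\ref{homotopy}), for any form $\beta$ on $Q$,
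$$
|u|^2=[\pi^*(Tu+D\beta),u]+[GDu,u]\le C\norm{Tu+D\beta}\,|u|+C\sqrt\theta\,|u|^2 .
$$
By (\ref{equiv}), $C$ does not depend on $\tau$. For small $\tau$ we get $\dist(Tu,\Ran D)\ge|u|/C$. On the other hand $\norm{DTu}=\norm{TDu}\le C\gamma\sqrt\theta\,|u|$. In view of (\ref{minmax}), this proves the first inequality in (\ref{count}).

Conversely, let $\alpha$ be coclosed and in the spectral subspace of $W/\gamma^2$ for $[0,\theta]$. The operator $Z=B^{-1}(1-\Pi)$ is uniformly bounded by (\ref{complement}). It preserves $\cS$ and commutes with $D$. Therefore
$$
\pi^*\alpha=\Pi\pi^*\alpha+\gamma^{-2}DZD^\sharp\pi^*\alpha+\rho,\qquad \rho=\gamma^{-2}ZD^\sharp\pi^*D\alpha .
$$
Since $\iota_k\pi^*=0$, formula (\ref{Dsharp}) gives $D^\sharp\pi^*=\gamma(\partial^*\!\cdot\psi)\pi^*$, which is a bounded operator. Hence $\norm\rho\le C\sqrt\theta\,\norm\alpha$.

Apply $T$ and take the scalar product with $\alpha$, which is orthogonal to exact forms. For any $\beta\in\cE$ we get
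$$
\norm\alpha^2=(T(\Pi\pi^*\alpha+D\beta)|\alpha)+(T\rho|\alpha)\le C|\Pi\pi^*\alpha+D\beta|\,\norm\alpha+C\sqrt\theta\,\norm\alpha^2 .
$$
For small $\theta$, the distance from $\Pi\pi^*\alpha$ to $D\cE$ is thus at least $\norm\alpha/C$. As $|D\Pi\pi^*\alpha|=|\Pi\pi^*D\alpha|\le C\gamma\sqrt\theta\,\norm\alpha$, the second inequality in (\ref{count}) follows.

\subsection{High friction}

Now $\kappa$ is small, and all constants depend only on $n$. Put $\eta^2=\theta+\kappa$. We show that the same two chain maps are almost isometric.

If $u$ lies in the spectral subspace of $B$ for $[0,\theta]$, then (\ref{energy}) and (\ref{equiv}) give $\norm{(1-\pi_0)u}\le C\eta|u|$. By Lemma \ref{chain},
$$
\norm{Tu}=(1+\cO(\eta^2))|u| .
$$
If moreover $u$ is coclosed and $\beta$ is an exact form on $Q$, then
$$
0=[\pi^*\beta,u]=(\beta|Tu)+\cO(\eta)\norm\beta\,|u| .
$$
So the exact part of $Tu$ has norm $\cO(\eta)|u|$, and $\dist(Tu,\Ran D)^2=(1+\cO(\eta^2))|u|^2$. Using the estimate of $\norm{Tu}$ for $Du$ as well, we obtain the first inequality in (\ref{count}).

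Let now $\alpha$ be a unit vector in the spectral subspace of $W/\gamma^2$ for $[0,\theta]$. The Weitzenb\"ock formula $W=a^*\!\cdot a+\cO(K)$ gives $\norm{a\alpha}\le C\gamma\eta$. Write $\pi^*\alpha=\sum_{j=0}^ny_j$, where $y_j$ is independent of $w$ and contains $j$ factors $\hat f^i$. Then $y_0=\alpha$ and $\cN y_j=jy_j$. By (\ref{B}),
$$
\rho_j:=(B-j)y_j=-\gamma^{-1}w\cdot a\,y_j+\gamma^{-2}\cK y_j .
$$
Thus $\rho_j=\cO(\eta)$. Since the first term is odd in $w$, we also have $[y_0,\rho_j]=\cO(\eta^2)$. By Proposition \ref{abstract},
$$
(1-\Pi)y_0=Z\rho_0=\cO(\eta),\qquad \Pi y_j=(B-j)^{-1}\Pi\rho_j=\cO(\eta)\quad(j\ge1).
$$
It follows that $[\Pi y_0,\Pi y_0]=1+\cO(\eta^2)$ and, for $j\ge1$,
$$
j[\Pi y_0,\Pi y_j]=[\rho_0,\Pi y_j]-[\Pi y_0,\rho_j]=\cO(\eta^2).
$$
Consequently
$$
\Pi\pi^*\alpha=y_0+\cO(\eta),\qquad |\Pi\pi^*\alpha|^2=1+\cO(\eta^2).
$$
If $\alpha$ is coclosed and $\beta\in D\cE$, then $T\beta$ is exact, and
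$$
[\Pi\pi^*\alpha,\beta]=(\alpha|T\beta)+\cO(\eta)|\beta|=\cO(\eta)|\beta| .
$$
Hence $\dist(\Pi\pi^*\alpha,D\cE)^2=1+\cO(\eta^2)$. Applying the norm estimate to $D\alpha$ as well, we get the second inequality in (\ref{count}).

\subsection{End of the proofs of Theorems \ref{main} and \ref{high}}

At $\theta=0$, (\ref{count}) gives $\nu_B^p(0)=\nu_W^p(0)=\dim H^p(Q;\mathbb C)$. The kernel of $P$ is the space of harmonic elements of $\cE$, so (i) is proved.

In either complex, the total number of eigenvalues $\le\theta$ in degree $p$ is
$$
\nu^p(\theta)+\nu^{p-1}(\theta)-\nu^{p-1}(0).
$$
So (\ref{count}) holds for these total numbers too. Taking $\theta=\lambda_j/\gamma$, we get $\sigma_j\le\Lambda\gamma\lambda_j$ for $j\le N$. Taking $\theta=\sigma_j/\gamma^2$, we see that $\sigma_j\le\theta_0\gamma^2$ implies $j\le N$ and $\gamma\lambda_j\le\Lambda\sigma_j$. This proves (iii) and (\ref{sharp}) when $\sigma_j\le\theta_0\gamma^2$. For the remaining $j\le N$, both $\sigma_j$ and $\gamma\lambda_j$ are comparable to $\gamma^2$, and the estimates hold after increasing $C$. \qed

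\section{Tunnel effect for a Morse potential}

In this section we prove Theorem \ref{morse}. We shall see that $\Pi\pi^*$ becomes asymptotically isometric on the small eigenspace once $Q$ carries the metric $g_\gamma$.

We recall the harmonic approximation for the Witten Laplacian \cite{HS1}. For any metric, $W^{(p)}$ has $m_p$ eigenvalues tending to $0$, and the others stay above a positive constant. The truncated ground states of the quadratic models at the critical points are at distance $o(1)$ from the small eigenspace, after normalization. By Theorem \ref{main}, if $\tau$ is small enough, then $\cE$ has dimension $m_p$ in degree $p$.

Consider first the one dimensional model. Its ground state is $\omega_k=1$ if $k>0$, and $\omega_k=|k|^{1/2}e^{-|k|y^2/2}dy$ if $k<0$. It is the same form for the metrics $dy^2$ and $s(k)^2dy^2$. For $k<0$, its squared norm is $\sqrt{2\pi|k|}$ in the first metric, and $\sqrt{2\pi|k|}/s(k)$ in the second. By (\ref{uk}),
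$$
[\pi^*\omega_k,u_k]=(|k|\mu\gamma)^{1/2}\iint e^{-\ell^2/2-w^2/2}\frac{dy\,dw}{\sqrt{2\pi}}=\sqrt{2\pi}\,\frac{\gamma\mu}{|k|^{1/2}} .
$$
Comparing with (\ref{ukuk}) and (\ref{mu}), we find that
\begin{equation}\label{three}
[u_k,u_k]=[\pi^*\omega_k,u_k]=\norm{\omega_k}^2_{s(k)^2dy^2} .
\end{equation}
This identity is trivial for $k>0$.

Let $x$ be a critical point, with Hessian eigenvalues $k_1,\dots,k_n$. Using the coordinates of section 4 and the flat representation, transplant $\bigwedge_i\omega_{k_i}$ and $\bigwedge_iu_{k_i}$ to a fixed small neighborhood of $x$, and multiply by a cutoff function on $Q$. Normalize both by the same constant, so that the resulting forms $\omega_x$ and $u_x$ satisfy $\norm{\omega_x}_{g_\gamma}=1$. By (\ref{three}),
\begin{equation}\label{gram}
[u_x,u_{x'}]=\delta_{xx'}+o(1),\qquad [\pi^*\omega_x,u_{x'}]=\delta_{xx'}+o(1).
\end{equation}
The local expressions in section 4 show that the coefficients of $P-P_q$, where $q(y)=\frac12V''(x)y\cdot y$, are $\cO(\sqrt h)$ times a power of $\langle y\rangle\jw$. Since $u_x$ is a truncated Gaussian, $\norm{Pu_x}=o(1)$. By (\ref{complement}), $(1-\Pi)u_x=o(1)$. Thus the $\Pi u_x$ form an asymptotically orthonormal basis of $\cE$.

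Let $\mathcal F$ be the small eigenspace of the Witten Laplacian for $g_\gamma$. It is a subcomplex, and the projections of the $\omega_x$ form an asymptotically orthonormal basis of it. By (\ref{gram}) and the uniform boundedness of $\Pi\pi^*$, the chain map $\Pi\pi^*:\mathcal F\to\cE$ has matrix $1+o(1)$ in these bases. It is therefore an isomorphism of complexes which changes norms by a factor $1+o(1)$.

By (\ref{minmax}), corresponding eigenvalues of the two Hodge Laplacians differ by a factor $1+o(1)$, however small they may be. These Laplacians are the Witten Laplacian for $g_\gamma$ and $\gamma P$, so (\ref{ratio}) follows. \qed

\section{Hyperbolic surfaces}

We finish with the proof of Theorem \ref{counter}. Let $w^\perp$ be the image of $w$ under the rotation by $\pi/2$. Consider the space $\mathcal V$ of vector fields $\phi(|w|^2/2)\,w^\perp$ in the Gaussian $L^2$ space on $\R^2$. It has the orthogonal basis
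$$
Y_k=L_k^1(|w|^2/2)\,w^\perp,\qquad k\ge0,
$$
where $L^1_k$ are the Laguerre polynomials. With $\cN_0=\partial^*\!\cdot\partial$ and $Y_{-1}=0$, we have
\begin{equation}\label{laguerre}
\cN_0Y_k=(2k+1)Y_k,\qquad |w|^2Y_k=2(k+1)(2Y_k-Y_{k-1}-Y_{k+1}).
\end{equation}

Two elements $Y',Y''$ of $\mathcal V$ commute with rotations, so they define a global $1$-form $u=Y'\cdot f+Y''\cdot\hat f$ on $M$, with $\nabla_iu=0$. Since $V=0$, we have $Xu=0$. The matrix $R_{ijlk}w_jw_l$ acts on $w^\perp$ as $-|w|^2$. With $Y=Y'+Y''$ and $t=h/\gamma^2$, Lemma \ref{weitz} gives
$$
Bu=\big(\cN_0Y'-t|w|^2Y\big)\cdot f+\big((\cN_0+1)Y''+t|w|^2Y\big)\cdot\hat f .
$$
Suppose that $s\ge0$ and that $Y\in\mathcal V\setminus0$ solves
\begin{equation}\label{pencil}
(\cN_0+s)(\cN_0+1+s)Y=t|w|^2Y .
\end{equation}
Since $|w|^2$ has the same order as $\cN_0$, iteration shows that $Y$ belongs to the domain of every power of $\cN_0$. Taking $Y'=(\cN_0+1+s)Y$ and $Y''=-(\cN_0+s)Y$, we obtain $u\in\cS$ with $Bu=-su$. The restriction of $u$ to a fiber is a nonzero multiple of $Y\cdot dw=|w|^2\phi(|w|^2/2)\,d\vartheta$, where $\vartheta$ is the polar angle. This form is not closed, so $du\ne0$.

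\medskip
Let first $s=0$, and write $Y=\sum(k+1)^{-1}y_kY_k$. By (\ref{laguerre}), equation (\ref{pencil}) becomes
$$
y_{k-1}+y_{k+1}=\Big(2-\frac{2k+1}t\Big)y_k\quad(k\ge0),\qquad y_{-1}=0 .
$$
The Bessel recurrence shows that $y_k=(-1)^kJ_{k+1/2-t}(t)$ is a nonzero solution of the first equation, and it decreases faster than any power of $k$. The condition $y_{-1}=0$ reads $J_{-t-1/2}(t)=0$.

The continuous function $t\mapsto J_{-t-1/2}(t)$ tends to $+\infty$ as $t\to0^+$. At $t=m-\frac12$, $m\ge1$, it equals $(-1)^mJ_m(m-\frac12)$. This has the sign $(-1)^m$, because the first positive zero of $J_m$ exceeds $m$. So there is a zero in each of the stated intervals.

\medskip
Finally, for $s\ge0$ put
$$
t(s)=\min_{Y\in\mathcal V\setminus0}\frac{((\cN_0+s)(\cN_0+1+s)Y|Y)}{\norm{|w|Y}^2} .
$$
We have $\norm{|w|Y}^2\le C(\cN_0Y|Y)$, and $\cN_0$ has compact resolvent. Hence the minimum is attained, at a solution of (\ref{pencil}) with $t=t(s)$. The function $t(s)$ is continuous and tends to infinity with $s$, and we have just seen that $t(0)<\frac12$. Every $t\ge\frac12$ is therefore equal to $t(s)$ for some $s>0$, and $-\gamma s$ is then an eigenvalue of $P^{(1)}$. This completes the proof of Theorem \ref{counter}. \qed

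\medskip\noindent
{\it Remark}. Pulling these forms back to the product of $Q$ with a flat torus gives the same conclusions in every dimension $n\ge2$. In these examples $K$ is a constant multiple of $h$. So the hypothesis $\gamma^2\ge CK$ of Theorem \ref{high} can be improved only in the value of $C$, among conditions on $\gamma$ and $K$ alone.

\end{document}
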